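\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\sect}{\par\bigskip\refstepcounter{section}\noindent\S\textbf{\thesection.}\ }
\title{Unirationality of the Moduli Variety of Curves of Genus 15}
\author{Claude}
\date{Autonomous unpublished manuscript}

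\begin{document}
\begin{abstract}
The moduli variety of curves of genus 15 is shown to be unirational over $\Q$. From recent theorems of Farkas and Verra we also deduce that the moduli variety of stable curves of genus 16 is rationally connected.
\end{abstract}
\maketitle

\sect Denote by $M_g$ the moduli variety of curves of genus $g\ge2$, and by $\Mb_g$ that of stable curves. It is rational for $g\le 6$, the case $g=3$ being Katsylo's theorem \cite{Ka}. It is stably rational for $g\le10$ \cite{SR}, and unirational for $g\le14$ by work of Severi, Sernesi, Chang--Ran and Verra \cite{Se,CR,Ve}. Bruno and Verra showed that $\Mb_{15}$ is rationally connected \cite{BV}. Farkas and Verra have recently shown that $\Mb_{16}$ is uniruled \cite{FV}. For $g=19$ and $g\ge22$ the variety $M_g$ is of general type \cite{HM,EH,FJP,Fa}. We settle the first genus in which unirationality was open.

\begin{theorem}\label{main}
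$M_{15}$ is unirational over $\Q$.
\end{theorem}

In particular, the curves defined over $\Q$ are Zariski dense in $M_{15}$.

Let $\cH$ be the open subscheme of the Hilbert scheme of $\p^4_\Q$ formed by the smooth connected nondegenerate curves $C$ of genus $15$ and degree $16$ such that
\begin{enumerate}
\item $H^1(T_{\p^4}|_C)=0$;
\item $C$ lies on exactly one cubic hypersurface, and this cubic is smooth.
\end{enumerate}
By (1), $\cH$ is smooth of dimension $66$ and the map $\cH\to M_{15}$ is dominant on every component. Only one component of the Hilbert scheme of smooth nondegenerate curves of this degree and genus dominates $M_{15}$ \cite{EH2}. Its general curve satisfies (1) by the Gieseker--Petri theorem, and it satisfies (2) by a result of Schreyer \cite[Proposition 2.1]{Sch}. (Schreyer checks this by computer; we need no other machine computation.) Thus $\cH$ is nonempty and geometrically irreducible, and Theorem \ref{main} follows from the next statement.

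\begin{theorem}\label{hilb}
$\cH$ is unirational over $\Q$.
\end{theorem}

Schreyer proved that $\cH/PGL_5$ is uniruled, and conjectured that the base of its maximal rationally connected fibration has dimension $3$ \cite{Sch}. Theorem \ref{hilb} disproves this conjecture.

Our last theorem is independent of the first two, and rests on the preprint \cite{FV}.

\begin{theorem}\label{sixteen}
$\Mb_{16}$ is rationally connected.
\end{theorem}

The proof of Theorem \ref{hilb} takes place in the Kuznetsov component of a cubic threefold $X$. We start with a curve of genus $6$ and degree $10$ and two lines $l_1,l_2$ on $X$; such configurations form a unirational variety. The curve gives an object of the Kuznetsov component. We extend this object by the ideal sheaves of $l_1$, of $l_1$ again, and of $l_2$. An equivalence of categories turns the result into the ideal sheaf of a general curve of $\cH$.

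Two earlier works are essential here. The idea of recovering $C$ from homological data on its cubic is Schreyer's, and Lemma \ref{psi} is a categorical version of his monad. From Li, Lin, Pertusi and Zhao \cite{LLPZ} we take the irreducibility of the moduli spaces of stable objects, and the idea of passing between these spaces by extensions with objects of small class. They work on a fixed cubic, where these spaces map onto the intermediate Jacobian and so are not unirational. They also point out that an application to curves requires the stability of their ideal sheaves. We prove this stability (Proposition \ref{stable}), let the cubic vary, and keep track of fields of definition. Proposition \ref{stable} is modelled on the canonical decomposition of a general representation of a quiver \cite{Sf}, and on the treatment of complete families in \cite{DL}.

The plan is the following. \S1 collects the facts about cubic threefolds. In \S2 we introduce generic objects and prove that the indecomposable ones are stable. \S3 treats extensions by the ideal sheaf of a line. In \S4 we construct the unirational variety of initial data, postponing one verification to \S6. Theorem \ref{hilb} is proved in \S5 and Theorem \ref{sixteen} in \S7.

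\sect Here we describe the category in which we work.

Let $X\subset\p^4$ be a smooth complex cubic threefold. For a subscheme $Y\subset X$ we write $I_Y$ for its ideal sheaf in $\cO=\cO_X$. The Kuznetsov component is
$$\cK=\{E\in D^b(X)\mid H^*(E)=H^*(E(-1))=0\},\qquad D^b(X)=\langle\cK,\cO,\cO(1)\rangle .$$
Its Serre functor $S$ satisfies $S^3\simeq[5]$ \cite{Ku}, and $S^{-1}(E)=L_{\cO}L_{\cO(1)}(E(2))[-3]$, where $L$ denotes left mutation. By Serre duality the contravariant functor $\mathbb D(E)=R\mathcal Hom(E,\cO(-1))$ preserves $\cK$.

We call a functor \emph{standard} if it is composed of shifts, twists by $\cO(n)$, mutations through the sheaves $\cO(n)$, and $\mathbb D$. Standard functors make sense over any field of definition of $X$. They can be applied to families, and they commute with base change.

Put $\zeta=e^{\pi i/3}$. There is a Bridgeland stability condition on $\cK$, with central charge $Z$ and phase function $\phi$, having the following properties.
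\begin{itemize}
\item[(S1)] $Z$ identifies the numerical Grothendieck group of $\cK$ with $\Z[\zeta]$, and $\chi(E,E)=-|Z(E)|^2$.
\item[(S2)] $S$ preserves (semi)stability and raises phases by $5/3$.
\item[(S3)] For every line $l\subset X$ the sheaf $I_l$ is stable, with $Z(I_l)=1$ and $\phi(I_l)=0$.
\item[(S4)] Stability is open in families. For primitive $v\in\Z[\zeta]$, the stable objects of class $v$ and given phase form a smooth irreducible projective variety $M(v)$, with tangent spaces $\Ext^1(E,E)$.
\end{itemize}
The stability condition was constructed in \cite{BLMS}. Its Serre invariance and the stability of the $I_l$ are proved in \cite{PY}. Since $S^3\simeq[5]$, the action of $\widetilde{GL}{}_2^+(\mathbb R)$ brings it to the above normal form; see \cite[\S5]{LLPZ}. For (S4) see \cite{BLMNPS} and \cite[Theorem 1.4(1)]{LLPZ}.

By (S2) and Serre duality, for semistable $A$ and $B$ we have
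\begin{equation}\label{range}
\Ext^n(A,B)\ne0\quad\Longrightarrow\quad 0\le\phi(B)+n-\phi(A)\le 5/3 .
\end{equation}
The Euler form is invariant under $S$, which acts on $\Z[\zeta]$ as multiplication by $\zeta^{-1}$. Together with (S1) and $\chi(A,B)=\chi(B,SA)$ this gives
\begin{equation}\label{euler}
\chi(A,B)=-\tfrac2{\sqrt3}\operatorname{Re}\bigl(e^{\pi i/6}\,\overline{Z(A)}\,Z(B)\bigr).
\end{equation}
In particular, $\chi(I_l,B)=-a$ if $Z(B)=a+b\zeta$. We put $\tau=S[-1]$. This functor raises phases by $2/3$, and
$$\Ext^1(A,B)^*=\Hom(B,\tau A)=\Hom(\tau^{-1}B,A).$$

\begin{lemma}\label{orbit}
The group generated by $S$, $[1]$ and $\mathbb D$ acts transitively on the classes with $|v|^2=19$, and on those with $|v|^2=31$.
\end{lemma}

\begin{proof}
The functor $S$ generates the six rotations of $\Z[\zeta]$. The isometry induced by $\mathbb D$ transposes the nonsymmetric form $\chi$, so it is a reflection. Since $19$ and $31$ are primes, an element of either norm is unique up to units and conjugation.
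\end{proof}

\begin{lemma}\label{ideal}
Let $C\subset X$ be a smooth connected curve of degree $d$. Then
$$\Hom(I_C,I_C)=\C,\qquad \Ext^1(I_C,I_C)=H^0(N_{C/X}),\qquad \Ext^2(I_C,I_C)=H^1(N_{C/X}),$$
$\chi(N_{C/X})=2d$, and $\chi(I_C,I_C)=1-2d$.
\end{lemma}

\begin{proof}
The only nonzero sheaves $\mathcal Ext^n(I_C,I_C)$ are $\cO$ for $n=0$ and $N_{C/X}$ for $n=1$. Use the local-to-global spectral sequence, the vanishing of $H^i(\cO)$ for $i>0$, and Riemann--Roch on $C$.
\end{proof}

Put $\cK'=\{G\in D^b(X)\mid H^*(G(3))=H^*(G\otimes T_{\p^4})=0\}$.

\begin{lemma}\label{psi}
The functor $\Psi(E)=L_{\cO(-3)}(E(-1))$ is an equivalence $\cK\to\cK'$ with a standard inverse. If $C\in\cH$ lies on $X$, then $I_C\in\cK'$.
\end{lemma}

\begin{proof}
Let $\Omega=\Omega^1_{\p^4}|_X$. The Euler sequence gives $\langle\cO(-1),\cO\rangle=\langle\Omega,\cO(-1)\rangle$. Since $\omega_X=\cO(-2)$, we obtain
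$$D^b(X)=\langle\cK(-1),\Omega,\cO(-1)\rangle=\langle\cO(-3),\cK(-1),\Omega\rangle=\langle\Psi(\cK),\cO(-3),\Omega\rangle .$$
Hence $\Psi(\cK)=\cK'$. The inverse is a right mutation followed by a twist.

The sheaves $\cO(3)$ and $\cO_C(3)$ have $34$ sections each and no higher cohomology. The restriction map between these spaces of sections is injective by condition (2) of \S0, so $H^*(I_C(3))=0$. The sheaves $T_{\p^4}|_X$ and $T_{\p^4}|_C$ have $24$ sections each and no higher cohomology, the latter by condition (1). Here restriction is injective because a nonzero vector field on $\p^4$ cannot vanish on an irreducible nondegenerate curve. So $H^*(I_C\otimes T_{\p^4})=0$.
\end{proof}

\sect In this section we define generic objects and find their structure.

From now on, a \emph{field} is a subfield of $\C$ finitely generated over $\Q$. A complex point of an integral scheme over a field is \emph{generic} if it lies over the generic point. Put $\Der_k=\Der_k(\C,\C)$.

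Suppose that $X$ is defined over $k$. A derivation $\partial\in\Der_k$ gives a $k$-homomorphism $\C\to\C[\varepsilon]$, $c\mapsto c+\varepsilon\,\partial c$, and hence a morphism $X\times\Spec\C[\varepsilon]\to X$. The pullback of $E\in D^b(X)$ under this morphism is a first order deformation of $E$. Denote its class by
$$\kappa_E(\partial)\in\Ext^1(E,E).$$
Morphisms are pulled back together with objects. We shall use the following properties.
\begin{itemize}
\item[(a)] $\kappa_F(\partial)\circ f=f[1]\circ\kappa_E(\partial)$ for every morphism $f\colon E\to F$.
\item[(b)] If $E$ is defined over $k'\supset k$, then $\kappa_E$ vanishes on $\Der_{k'}$.
\item[(c)] Every $E$ is the member at a generic point $w$ of a family of perfect complexes over some smooth $k$-variety $W$. For any such family, $\kappa_E$ is the surjection $\Der_k\to T_wW$ followed by the Kodaira--Spencer map. In particular, $\kappa_E$ is linear.
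\item[(d)] A standard functor $\Phi$ takes $\kappa_E(\partial)$ to $\pm\kappa_{\Phi E}(\partial)$.
\end{itemize}

\begin{definition}
An object $E$ is \emph{$k$-generic} if $\kappa_E\colon\Der_k\to\Ext^1(E,E)$ is surjective.
\end{definition}

By (d), standard equivalences (covariant or contravariant) preserve this property. In the next three statements $E$ is a $k$-generic object of $\cK$, and
$$A\xrightarrow{\ i\ }E\xrightarrow{\ p\ }Q\longrightarrow A[1]$$
denotes a triangle in $\cK$ with $A$ and $Q$ nonzero.

\begin{lemma}\label{gap}
If $A$ and $Q$ are semistable and $\phi(A)\ge\phi(Q)$, then $\phi(A)-\phi(Q)\ge2/3$.
\end{lemma}

\begin{proof}
By \eqref{range}, the groups $\Ext^2(A,A)$, $\Ext^2(Q,Q)$ and $\Ext^2(Q,A)$ vanish. Hence so does $\Ext^2(Q,E)$, and both maps
$$\Ext^1(E,E)\to\Ext^1(A,E)\to\Ext^1(A,Q)$$
are surjective. Their composite sends $\kappa_E(\partial)$ to $(p\circ i)[1]\circ\kappa_A(\partial)=0$. Therefore $\Ext^1(A,Q)=0$.

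Suppose that $\gamma=\phi(A)-\phi(Q)<2/3$. By \eqref{range}, only $\Hom$ and $\Ext^2$ contribute to $\chi(A,Q)$, so $\chi(A,Q)\ge0$. But by \eqref{euler} this number is a negative multiple of $\cos(\pi/6-\pi\gamma)>0$, a contradiction.
\end{proof}

\begin{lemma}\label{pieces}
Suppose that every Harder--Narasimhan factor of $A$ has greater phase than every such factor of $Q$. Then
$$(\kappa_A,\kappa_Q)\colon\Der_k\to\Ext^1(A,A)\oplus\Ext^1(Q,Q)$$
is surjective.
\end{lemma}

\begin{proof}
We have $\Hom(A,Q)=0$, and $\Ext^2(Q,A)=0$ by \eqref{range}. Take $\alpha\in\Ext^1(A,A)$ and $\beta\in\Ext^1(Q,Q)$. The square which they form with $Q\to A[1]$ commutes, since both composites lie in $\Ext^2(Q,A)$. So there is $\xi\in\Ext^1(E,E)$ with $\xi\circ i=i[1]\circ\alpha$ and $p[1]\circ\xi=\beta\circ p$. Write $\xi=\kappa_E(\partial)$. By (a),
$$i[1]\circ(\alpha-\kappa_A(\partial))=0,\qquad(\beta-\kappa_Q(\partial))\circ p=0 .$$
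Thus both differences come from $\Hom(A,Q)=0$.
\end{proof}

\begin{proposition}\label{stable}
$E$ is a direct sum of stable objects whose phases differ pairwise by at least $2/3$. In particular, $E$ is stable if it is indecomposable, or if its Harder--Narasimhan phases lie in an interval of length less than $2/3$.
\end{proposition}

\begin{proof}
Let $E_1,\dots,E_n$ be the Harder--Narasimhan factors, in order of decreasing phase. Applying Lemma \ref{pieces} repeatedly, we see that each $E_j$ is $k$-generic. So is each subquotient with the two factors $E_j,E_{j+1}$. By Lemma \ref{gap}, each $E_j$ is stable and $\phi(E_j)-\phi(E_{j+1})\ge2/3$.

It remains to prove that $\Ext^1(E_m,E_j)=\Hom(E_j,\tau E_m)^*$ is zero for $j<m$. The objects $E_j$ and $\tau E_m$ are stable, and $\phi(E_j)\ge\phi(\tau E_m)$. So a nonzero morphism between them is an isomorphism, and it can exist only for $m=j+1$. In that case $\kappa_{E_j}(\partial)=0$ implies $\kappa_{E_{j+1}}(\partial)=0$, by (d). This contradicts Lemma \ref{pieces} for the subquotient with factors $E_j,E_{j+1}$, because $\Ext^1(E_{j+1},E_{j+1})\neq0$ by (S1) and \eqref{range}.
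\end{proof}

\begin{corollary}\label{curves}
Let $W$ be an integral open subscheme of the $\Q$-scheme of tuples $(X,C_1,\dots,C_n)$, where $X$ is a smooth cubic threefold and the $C_j\subset X$ are smooth connected curves. Take a generic point of $W$.
\begin{enumerate}
\item $I_{C_j}$ is generic over the field of definition of $X$ and the curves $C_m$, $m\ne j$.
\item Suppose that each $I_{C_j}$ is the image of an object of $\cK$ under a twist or under $\Psi$. Then these objects are stable, and $X$ is a generic point of the space $\p^{34}_\Q$ of cubics.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $k'$ be the field in question. Since $W$ is reduced and the point is generic, $\Der_{k'}$ maps onto the tangent space of the fibre of the map forgetting $C_j$. This tangent space is $H^0(N_{C_j/X})=\Ext^1(I_{C_j},I_{C_j})$.

(2) The objects are generic and indecomposable, hence stable. By \eqref{range} and Lemma \ref{ideal}, $H^1(N_{C_j/X})=0$ for all $j$. So $W\to\p^{34}$ is smooth at our point, and therefore dominant.
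\end{proof}

\sect This section deals with extensions by the ideal sheaf $T=I_l$ of a line $l\subset X$.

\begin{lemma}\label{onto}
Let $F$ be stable, with $0<\phi(F)<2/3$ and $|Z(F)|>1$. For every nonzero $f\colon T\to F$ the map
$$\mu_f\colon\Ext^1(F,F)\to\Ext^1(T,F),\qquad\xi\mapsto\xi\circ f,$$
is surjective.
\end{lemma}

\begin{proof}
The transpose of $\mu_f$ is the map $\Hom(\tau^{-1}F,T)\to\Hom(\tau^{-1}F,F)$ given by composition with $f$. Put $\psi=\phi(F)$. The objects $\tau^{-1}F$, $T$ and $F$ belong to the heart formed by the objects with phases in $[\psi-2/3,\psi+1/3)$. So it suffices to show that $f$ is a monomorphism in this heart.

Let $N$ be the kernel and $J$ the image of $f$, and suppose that $N\ne0$. The phases of $N\subset T$ lie in $[\psi-2/3,0]$, and those of $J\subset F$ lie in $[\psi-2/3,\psi]$. Hence the angle between $Z(N)$ and $Z(J)$ is at most $2\pi/3$. Put $x=|Z(N)|$ and $y=|Z(J)|$. By (S1), $x,y\ge1$, and
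$$1=|Z(N)+Z(J)|^2\ge x^2+y^2-xy\ge xy\ge1 .$$
So $y=1$ and the angle equals $2\pi/3$. It follows that $J$ is semistable of phase $\psi$. As $F$ is stable, $J=F$. This contradicts $|Z(F)|>1$.
\end{proof}

Now let $k\subset k'\subset K$ be fields, and let $a\in\{-2,-1,0\}$. Assume that
\begin{itemize}
\item $X$ is defined over $k$, the line $l$ is defined over $k'$, and $T$ is $k$-generic;
\item $F$ is a $k'$-generic stable object defined over $K$, with $Z(F)=a+5\zeta$ and $0<\phi(F)<2/3$.
\end{itemize}
Choose a basis $e_1,\dots,e_r$ of $\Ext^1(F,T)$ defined over $K$, and complex numbers $t_1,\dots,t_r$ algebraically independent over $K$. The class $e=\sum t_je_j$ gives a triangle
$$T\xrightarrow{\ i\ }E\longrightarrow F\xrightarrow{\ e\ }T[1].$$
The object $E$ is defined over the purely transcendental extension $K(t_1,\dots,t_r)$ of $K$.

\begin{proposition}\label{step}
\begin{enumerate}
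\item $E$ is $k$-generic and stable, $Z(E)=a+1+5\zeta$, and $0<\phi(E)<2/3$.
\item If $a=-2$, then $E$ is even $k'$-generic.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We first check that
\begin{equation}\label{vanish}
\Ext^1(T,F)=0 .
\end{equation}
By \eqref{range} and \eqref{euler}, $\dim\Hom(T,F)-\dim\Ext^1(T,F)=-a\ge0$. So we may assume that there is a nonzero $f\colon T\to F$. Every element of $\Ext^1(F,F)$ has the form $\kappa_F(\partial)$ with $\partial\in\Der_{k'}$. Hence $\mu_f=0$ by (a) and (b), and \eqref{vanish} follows from Lemma \ref{onto}.

Represent $T$ and $F$ by bounded below complexes of injectives, and $E$ by their direct sum with a triangular differential. Let $U\subset\Hom^\bullet(E,E)$ be the subcomplex of maps preserving $T$. The filtration
$$\Hom^\bullet(F,T)\subset\Hom^\bullet(F,E)\subset U\subset\Hom^\bullet(E,E)$$
gives exact sequences
\begin{gather*}
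\Ext^1(F,T)\to\Ext^1(F,E)\to\Ext^1(F,F),\\
\Ext^1(F,E)\to H^1(U)\to\Ext^1(T,T),\\
H^1(U)\to\Ext^1(E,E)\to\Ext^1(T,F).
\end{gather*}
A first order deformation of the triple $(T,F,e)$ adds to the differential of $E$ a cocycle of $U$, multiplied by $\varepsilon$. This cocycle lies in $\Hom^\bullet(F,E)$ if $T$ is kept constant, and in $\Hom^\bullet(F,T)$ if both $T$ and $F$ are kept constant. Thus $\kappa_E$ lifts to compatible Kodaira--Spencer maps
$$\Der_K\to\Ext^1(F,T),\qquad\Der_{k'}\to\Ext^1(F,E),\qquad\Der_k\to H^1(U).$$
The first of them is $\partial\mapsto\sum\partial(t_j)e_j$, which is surjective. The second is then surjective by the first exact sequence, since $F$ is $k'$-generic. The third is surjective by the second exact sequence, since $T$ is $k$-generic. By the last sequence and \eqref{vanish}, $E$ is $k$-generic.

The Harder--Narasimhan phases of $E$ lie in $[0,\phi(F)]$. So $E$ is stable by Proposition \ref{stable}. The assertions about its class and phase are now clear.

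(2) Put $V=\kappa_E(\Der_{k'})$. We have just seen that $V$ is the image of $\Ext^1(F,E)$ in $\Ext^1(E,E)$. In other words, $V$ is the kernel of $\mu_i\colon\Ext^1(E,E)\to\Ext^1(T,E)$. By Lemma \ref{onto}, the spaces $\Ext^1(E,E)/V$ and $\Ext^1(T,E)$ have the same dimension $n$. We must show that $n=0$.

Let $f\in\Hom(T,E)$. By (a) and (b), $\mu_f$ vanishes on $V$, so it induces a map
$$\bar\mu_f\colon\Ext^1(E,E)/V\to\Ext^1(T,E).$$
This map depends linearly on $f$, and by Lemma \ref{onto} it is an isomorphism for every $f\ne0$. Suppose that $n>0$. Then $\det\bar\mu_f$ is a form of positive degree on $\Hom(T,E)$ with no nontrivial zero. But $Z(E)=-1+5\zeta$, so $\chi(T,E)=1$ and $\dim\Hom(T,E)=n+1\ge2$. This is a contradiction.
\end{proof}

\sect We now construct the variety from which the parametrization starts.

Let $\cB$ be the open subscheme of the Hilbert scheme of $\p^4_\Q$ formed by the connected nodal curves $B$ of degree $10$ and arithmetic genus $6$ which lie on no quadric and satisfy $H^1(\cO_B(1))=0$. For $B\in\cB$ the Euler sequence gives $H^1(T_{\p^4}|_B)=0$. Hence $\cB$ is smooth, and the smooth curves are dense in it.

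Let $B\in\cB$. Then $h^0(\cO_B(1))=5$ and $h^0(\cO_B(2))=15$, so the restriction maps for linear forms and for quadrics are bijective. It follows that the ideal of $B$ in $\p^4$ is $3$-regular, and that the cubics through $B$ form a $\p^9$. Moreover, for every smooth cubic $X\supset B$,
\begin{equation}\label{inK}
I_B(2)\in\cK .
\end{equation}

Let $P$ be the scheme of quadruples $(X,B,l_1,l_2)$, where $B\in\cB$, $X$ is a smooth cubic containing $B$, and $l_1,l_2$ are lines on $X$.

\begin{lemma}\label{example}
There is a complex point of $P$ for which $B$, $l_1$, $l_2$ are pairwise disjoint and $H^1(X,I_{B\cup l_1\cup l_2}(3))=0$.
\end{lemma}

The proof is given in \S6.

\begin{proposition}\label{start}
$P$ is smooth, geometrically irreducible, and unirational over $\Q$.
\end{proposition}

\begin{proof}
A general curve of genus $6$ is the normalization of a plane sextic with nodes at the four points of the standard projective frame. Choose ten general points $p_1,\dots,p_{10}$ of the plane. Choose next a member of the $\p^5$ of sextics which pass through them and are singular at the four fixed points. Finally choose a basis of sections of $\cO(p_1+\dots+p_{10})$ on its normalization. These choices form a $\Q$-rational variety. Every line bundle of degree $10$ on a curve of genus $6$ is effective, so this variety dominates $\cB$. Thus $\cB$ is geometrically irreducible and unirational over $\Q$.

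The pairs $(X,B)$ form an open subset of a $\p^9$-bundle over $\cB$. The lines on a smooth cubic threefold form a smooth irreducible surface \cite{CG}, and these surfaces form a smooth family. Hence $P$ is smooth and geometrically irreducible.

The conditions of Lemma \ref{example} therefore define a dense open subset of $P$. They say that $B\cup l_1\cup l_2$ imposes $25+4+4=33$ independent conditions on the $35$ cubic forms. So this subset is open in the projectivization of a vector bundle of rank $2$ over an open subset of $\cB\times G\times G$, where $G$ is the Grassmannian of lines in $\p^4$. The proposition follows.
\end{proof}

\sect Here we prove Theorem \ref{hilb}.

Take a generic point $(X,B,l_1,l_2)$ of $P$, and let $K_0\simeq\Q(P)$ be its field of definition. Let
$$k\subset k'\subset k''\subset K_0$$
be the fields of definition of $X$, of $(X,l_2)$, and of $(X,l_1,l_2)$. By Corollary \ref{curves}, \eqref{inK} and (S3), the cubic $X$ is generic over $\Q$, and
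$$I_{l_2}\text{ is $k$-generic},\qquad I_{l_1}\text{ is $k'$-generic},\qquad I_B(2)\text{ is $k''$-generic}.$$

By Lemma \ref{ideal} and (S1), $|Z(I_B(2))|^2=19=|-2+5\zeta|^2$. By Lemma \ref{orbit}, a standard equivalence takes $I_B(2)$ to an object $E_0\in\cK$ of class $-2+5\zeta$. This object is defined over $K_0$. It is $k''$-generic and indecomposable, hence stable. After an even shift we have $0<\phi(E_0)<2/3$.

Apply Proposition \ref{step} three times, obtaining triangles
$$I_{l_1}\to E_1\to E_0,\qquad I_{l_1}\to E_2\to E_1,\qquad I_{l_2}\to E_3\to E_2 .$$
In the first two steps the pair of fields is $k'\subset k''$, and in the third it is $k\subset k'$. We use part (2) of the proposition in the first step and part (1) in the other two. The resulting stable objects are as follows.
$$\begin{array}{c|cccc}
 &E_0&E_1&E_2&E_3\\ \hline
Z&-2+5\zeta&-1+5\zeta&5\zeta&1+5\zeta\\
|Z|^2&19&21&25&31\\
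\text{generic over}&k''&k''&k'&k
\end{array}$$
The object $E_3$ is defined over a purely transcendental extension $K_3$ of $K_0$. By Proposition \ref{start}, $K_3$ embeds in a field of rational functions over $\Q$. So it is enough to embed $\Q(\cH)$ in $K_3$.

By condition (2) of \S0, $\cH$ is an open subscheme of the scheme of pairs consisting of a smooth cubic and a curve on it. By Lemma \ref{psi} and Corollary \ref{curves}, it dominates $\p^{34}$. So there is a generic point $C_0$ of $\cH$ whose cubic is our $X$. The object $\Psi^{-1}(I_{C_0})$ is $k$-generic and indecomposable, and the square of the modulus of its class is $2\cdot16-1=31$. By Lemma \ref{orbit} and Proposition \ref{stable}, there is a standard equivalence $\Phi$ of $\cK$, possibly contravariant, such that
$$E'=\Phi\Psi^{-1}(I_{C_0})$$
is $k$-generic and stable, with the same class and phase as $E_3$. The inverse of $\Phi$ is standard too.

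\begin{lemma}\label{iscurve}
We have $\Psi\Phi^{-1}(E_3)\simeq I_C$ for a curve $C\in\cH$ which lies on $X$ and is defined over $K_3$.
\end{lemma}

\begin{proof}
Spread $E_3$ out to a family of objects of $\cK$ over a smooth $k$-variety $W$ with function field $K_3$. Spread $E'$ out to a family over a smooth $k$-variety $W'$, all of whose members have the form $\Phi\Psi^{-1}(I_{C'})$ with $C'\in\cH$, $C'\subset X$.

By (c), the Kodaira--Spencer maps of these families are surjective at the points corresponding to $E_3$ and $E'$. By (S4), near these two points we obtain maps from $W_\C$ and $W'_\C$ to $M(1+5\zeta)$ with surjective differentials. Since $M(1+5\zeta)$ is irreducible, their images meet.

Apply $\Psi\Phi^{-1}$ to the family over $W$, and call the result $\mathcal G$. We have shown that the fibre of $\mathcal G$ at some point of $W$ is the ideal sheaf of a curve from $\cH$. Over a Zariski neighbourhood $W^0\subset W$ of this point, $\mathcal G$ is a flat family of torsion free sheaves of rank $1$ with trivial determinant. Its double dual is reflexive of rank $1$ on a smooth variety, hence invertible. The map $\mathcal G\to\mathcal G^{**}$ is injective on the fibres. So it defines a flat family of subschemes of $X$ over $W^0$, whose ideal sheaves are the fibres of $\mathcal G$. Since $\cH$ is open in the Hilbert scheme, the generic member of this family belongs to $\cH$. This member is the required curve.
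\end{proof}

The sheaf $I_C$ is $k$-generic, because $E_3$ is. The map $\kappa_{I_C}$ factors through $\Der_k(k(C),\C)$, where $k(C)$ is the field of definition of the pair $(X,C)$. Therefore
$$\operatorname{trdeg}_k k(C)\ge h^0(N_{C/X})\ge32 .$$
Since $X$ is generic, $\operatorname{trdeg}_\Q k=34$. Since $X$ is the only cubic through $C$, the field $k(C)$ is the residue field of the point $C\in\cH$. Its transcendence degree over $\Q$ is at least $66=\dim\cH$. Hence $C$ is a generic point of $\cH$, and
$$\Q(\cH)\simeq k(C)\subset K_3 .$$
This proves Theorem \ref{hilb}, and with it Theorem \ref{main}. \qed

\sect It remains to prove Lemma \ref{example}. The curve $B$ will be the union of a rational normal quartic and a sextic of genus $3$ lying in a hyperplane.

\emph{The lines and the cubic.} Let $R\subset\p^4$ be a rational normal quartic, and let $\Pi_0$ be a hyperplane transversal to it. The four points of $R\cap\Pi_0$ span $\Pi_0$. The quadric forms on $\Pi_0$ vanishing on two skew lines form a space of dimension $4$, and all spanning quadruples of points are projectively equivalent. So there are skew lines $l_1,l_2\subset\Pi_0$, disjoint from $R$, such that no quadric of $\Pi_0$ contains $l_1$, $l_2$ and $R\cap\Pi_0$.

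Put $Y=R\cup l_1\cup l_2$. A quadric of $\p^4$ containing $Y$ would be the union of $\Pi_0$ and a hyperplane containing $R$, so there is no such quadric. Since $h^0(\cO_Y(2))=15$, the restriction of quadrics to $Y$ is bijective. Also $H^1(\cO_Y(1))=0$. Hence the ideal of $Y$ is $3$-regular, and so it is generated by cubics.

A general cubic $X\supset Y$ is smooth outside $Y$ by Bertini's theorem. It is smooth along $Y$ because a general section of the globally generated rank $3$ bundle $N^*_{Y/\p^4}(3)$ has no zeros. Fix such an $X$. Then
\begin{equation}\label{Y}
H^1(X,I_Y(2))=0 .
\end{equation}

\emph{The sextic.} Let $\Pi$ be a general hyperplane. Put
$$\Sigma=X\cap\Pi,\qquad\Delta=R\cap\Pi,\qquad q_j=l_j\cap\Pi .$$
Then $\Sigma$ is a smooth cubic surface, and $\Delta$ consists of four points spanning $\Pi$.

The surface of lines on $X$ is irreducible and $l_1$ does not meet $R$. So the lines of $X$ meeting $R$ form a family of dimension at most $1$. Each line lies in a $\p^2$ of hyperplanes, so $\Pi$ contains none of them. Thus no point of $\Delta$ lies on a line of $\Sigma$. The lines joining $l_1$ to $l_2$ sweep out $\Pi_0\not\subset X$. Thus the line $q_1q_2$ does not lie on $\Sigma$.

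Represent $\Sigma$ as the blow-up of $\p^2$ at six points. Let $\ell$ be the class of a line of $\p^2$, and let $\epsilon$ be the sum of the six exceptional curves, so that the hyperplane class is $h=3\ell-\epsilon$. The six points and the image of $\Delta$ are ten distinct points of $\p^2$. They lie on no cubic, since $\Delta$ lies on no member of $|h|$. Hence their ideal sheaf is $4$-regular, and is generated by quartics.

A general quartic through the ten points is therefore smooth. Its strict transform $D\in|4\ell-\epsilon|$ is a smooth curve of degree $6$ and genus $3$, which contains $\Delta$ and avoids $q_1$ and $q_2$.

\emph{The curve $B$.} Put $B=R\cup D$. This is a connected nodal curve of degree $10$ and arithmetic genus $6$, disjoint from $l_1$ and $l_2$. From the exact sequence
$$0\to\cO_R(1)(-\Delta)\to\cO_B(1)\to\cO_D(1)\to0$$
we get $H^1(\cO_B(1))=0$. Restricting the ideal sheaves to $\Sigma$ gives exact sequences
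\begin{gather*}
0\to I_R(1)\to I_B(2)\to\cO_\Sigma(2\ell-\epsilon)\to0,\\
0\to I_Y(2)\to I_{B\cup l_1\cup l_2}(3)\to\cO_\Sigma(5\ell-2\epsilon)\otimes I_{\{q_1,q_2\}/\Sigma}\to0 .
\end{gather*}
The six points lie on no conic, and $R$ lies in no hyperplane. So the first sequence shows that $B$ lies on no quadric. Hence $B\in\cB$.

The class $5\ell-2\epsilon$ is the pullback of $\cO_{\p^2}(1)$ under the contraction of another set of six disjoint lines of $\Sigma$. The points $q_1,q_2$ do not lie on a common line of $\Sigma$, so they have distinct images under this contraction. Hence the last term of the second sequence has $H^1=0$. Together with \eqref{Y} this gives $H^1(I_{B\cup l_1\cup l_2}(3))=0$. \qed

\sect Finally we prove Theorem \ref{sixteen}. Here the ground field is $\C$.

Let $\Delta_0,\dots,\Delta_8$ be the boundary divisors of $\Mb_{16}$, and let $\lambda,\delta_0,\dots,\delta_8$ be the usual basis of its rational Picard group. We use three results.
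\begin{enumerate}
\item[(i)] $\Mb_{16}$ is uniruled. Through a general point of $\Delta_0$ there passes a rational curve $\Gamma\subset\Delta_0$ with $\Gamma\cdot\lambda=22$, $\Gamma\cdot\delta_0=143$, and $\Gamma\cdot\delta_j=0$ for $j\ge1$ \cite[Theorems 1, 2 and \S3]{FV}.
\item[(ii)] If a prime divisor other than the $\Delta_j$ has class $a\lambda-\sum b_j\delta_j$, then $b_1\ge12b_0-a$, and $b_j\ge(6j+18)b_0-(j+1)a$ for $2\le j\le8$ \cite{FP}.
\item[(iii)] The canonical class is $13\lambda-2\delta_0-3\delta_1-2\sum_{j\ge2}\delta_j$, and pluricanonical forms on the smooth locus of $\Mb_{16}$ extend to a resolution \cite{HM}.
\end{enumerate}

Let $\pi\colon M^0\to N$ be the maximal rationally chain connected fibration of the normal variety $\Mb_{16}$ \cite[IV.5]{Ko}. Thus $M^0\subset\Mb_{16}$ is open and dense, and $\pi$ is proper with rationally chain connected fibres. Every rational curve which meets a very general fibre $F$ is contained in $F$. By (i), $\dim F>0$.

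Suppose that $\dim N>0$. Let $D$ be the closure of a component of the preimage of a general hyperplane section of $N$. This is a prime divisor, different from the $\Delta_j$ and disjoint from $F$. Write its class as $a\lambda-\sum b_j\delta_j$. The class $\lambda$ is positive on every complete curve in $M_{16}$, and any two points of $M_{16}$ lie on an irreducible complete curve (use the Satake compactification). Taking such a curve which meets $D$ without lying in it, we see that $a>0$.

It follows that $D$ meets every complete curve in $M_{16}$. Hence $F$ meets the boundary. For $1\le j\le8$, the divisor $\Delta_j$ is the image of $\Mb_{j,1}\times\Mb_{16-j,1}$, and $\Mb_{j,1}$ is unirational \cite{Lo}. So every point of $\Delta_j$ is joined to a point of $\Delta_0$ by a chain of rational curves. Therefore $F$ meets $\Delta_0$.

Thus $\Delta_0\cap M^0$ dominates $N$, and a very general point of $\Delta_0$ lies on a very general fibre. The curve $\Gamma$ through this point is contained in the fibre, so
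$$0=D\cdot\Gamma=22a-143b_0 .$$
Hence $a=13t$ and $b_0=2t$ with $t>0$. By (ii), $b_1\ge11t$, and $b_j\ge(23-j)t$ for $2\le j\le8$. By (iii), the canonical class is then the sum of $D/t$ and an effective combination of boundary divisors. So a resolution of $\Mb_{16}$ carries a nonzero pluricanonical form. This contradicts (i).

We conclude that $N$ is a point, that is, $\Mb_{16}$ is rationally chain connected. It has only quotient singularities, and a rationally chain connected projective variety with log terminal singularities is rationally connected \cite{HMc}. \qed

\end{document}
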